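# Topological rigidity of the GL₂(ℝ)-action and of the horocycle flow on moduli spaces of translation surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study continuous maps from an orbit closure of translation surfaces to a stratum which send $\mathrm{GL}_2^+(\mathbb R)$-orbits into orbits. Unless its image lies in one orbit, such a map becomes linear in period coordinates after a slide along the orbits and possibly a reflection. We deduce that, in genus at least two, a component of a stratum is determined by its topology together with its partition into orbits, or into horocycles, and we find all homeomorphisms preserving either partition.

§0. Introduction
§1. Review of the dynamics on strata
§2. The local theory at closed geodesics
§3. Orbit-preserving maps on orbit closures
§4. Linear isomorphisms between strata
§5. Orbit equivalences between horocycle flows
§6. On maps of lines that preserve concurrency

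## §0. Introduction

Let $\mathcal H$ be a stratum of translation surfaces $(X,\omega)$, possibly with marked points, regarded simply as a topological space. The group $\mathrm{GL}_2(\mathbb R)$ acts on $\mathcal H$. Set $G=\mathrm{GL}_2^+(\mathbb R)$ and
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad \iota=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
An *orbit* means a $G$-orbit, and a *horocycle* means an orbit of $U=\{u_s\}$. A bar denotes the quotient by $\pm1$, and a subscript $1$ the locus of area one.

The theory of this action is modelled on homogeneous dynamics, where the partition into orbits is known to determine the algebraic structure.

**Theorem A (Benardete, Witte).** *For $i=1,2$, let $G_i$ be a connected noncompact simple Lie group with trivial centre, other than $\mathrm{PSL}_2(\mathbb R)$. Let $\Gamma_i\subset G_i$ be a lattice and $X_i\subset G_i$ a connected unimodular Lie subgroup. Suppose that $X_1$ has a dense orbit in $\Gamma_1\backslash G_1$. Then every homeomorphism $\Gamma_1\backslash G_1\to\Gamma_2\backslash G_2$ carrying $X_1$-orbits onto $X_2$-orbits is the composite of an affine map and a map preserving each orbit.*

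This is a case of the main result of [Witte], which extends [Benardete]. Non-invertible maps between solvmanifolds are treated in [Bernstein-Morris]. For horocycle flows of compact hyperbolic surfaces, topological rigidity is due to [Marcus] and measurable rigidity to [Ratner].

On strata, orbit closures are linear in period coordinates ([Eskin-Mirzakhani], [Eskin-Mirzakhani-Mohammadi]), whereas horocycle closures may be fractal ([Chaika-Smillie-Weiss]). Invariant algebraic correspondences between strata are studied in [Apisa-Wright] and [Zhang]. There, equivariance and linearity are part of the hypotheses. For the related earthquake flow, [Arana-Herrera-Wright] determines the orbifold automorphisms that rescale time by a constant. None of these results addresses the analogue of Theorem A.

**Question 0.1.** Must a continuous map between orbit closures which sends orbits into orbits come from a linear map?

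**Question 0.2.** Can different components of strata be topologically orbit equivalent, for $G$ or for $U$? What are the self-equivalences of one component?

We know of no earlier answer to either question for any stratum of genus at least two. We answer both. Call a map *linear* if it is locally given, in period coordinates, by a real-linear map of cohomology that preserves the intersection pairing (cf. Definition 1.7). Linear maps are $G$-equivariant. Examples are the maps that forget marked points and, after rescaling, the maps given by coverings.

**Theorem B (Linearity of Orbit-Preserving Maps).** *Let $\mathcal M\subset\mathcal H$ be an orbit closure, $\mathcal H'$ a stratum, and $f:\mathcal M\to\mathcal H'$ a continuous map sending each orbit into an orbit. Suppose that $f(\mathcal M)$ is not contained in one orbit. Then there is a unique pair, consisting of a linear map $\Phi:\mathcal M\to\overline{\mathcal H'}$ and a continuous map $h:\mathcal M\to\overline{\mathrm{GL}_2(\mathbb R)}$, such that*
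$$f(x)=h(x)\,\Phi(x)\quad\text{in }\overline{\mathcal H'}.$$

In particular, two orbit closures which are not single orbits, and which are topologically orbit equivalent, are linearly isomorphic modulo $\pm1$ and reflection (cf. Theorem 3.1 and Corollary 3.2).

In the next two statements, $\mathcal C$ and $\mathcal C'$ are connected components of strata of genus at least two, without marked points (cf. Theorems 4.1 and 5.1).

**Theorem C (Rigidity of the Orbit Foliation of a Stratum).** *Let $f:\mathcal C\to\mathcal C'$ be a homeomorphism carrying orbits onto orbits. Then $\mathcal C=\mathcal C'$, and either $f$ or $\iota\circ f$ preserves every orbit.*

**Theorem D (Topological Rigidity of the Horocycle Flow).** *Let $f:\mathcal C_1\to\mathcal C'_1$ be a homeomorphism carrying horocycles onto horocycles. Then $\mathcal C=\mathcal C'$, and*
$$f(x)=u_{\tau(x)}\,d\,x$$
*for a diagonal matrix $d$ of determinant $\pm1$ and a continuous function $\tau$.*

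No compatibility with time parameters, measures or orbifold structures is assumed, and there is no condition at infinity.

Here is an outline of the proof of Theorem B. The classes of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ span a line in the projective space of real cohomology, and locally the orbits correspond to these lines. So $f$ induces a continuous map $F$ from an open set of lines to lines. At a closed Teichmüller geodesic, the lines through one point form the stable set of the return map, and a continuous map respects stable sets. Since closed geodesics are dense, $F$ sends concurrent lines to concurrent lines. This argument needs no metric control of $f$, which is why noncompactness does no harm. Linearity then comes from the following statement (cf. Theorem 6.1).

**Theorem E (Partial Maps of Lines).** *Let $V,V'$ be finite-dimensional real vector spaces with $\dim V\ge3$. Let $F$ be a continuous map from a nonempty open set of lines of $\mathbb P(V)$ to the space of lines of $\mathbb P(V')$, sending concurrent families to concurrent families. Then, on some nonempty open subset, either all values of $F$ are concurrent or $F$ is induced by a linear map of rank at least $3$.*

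This is a local, non-injective relative of the fundamental theorem of projective geometry and of [Chow]. For injective maps of points, compare [Shiffman]. The idea of extracting an incidence-preserving map from dynamics and then linearizing it goes back to [Mostow].

After the review in §1, we prove Theorem B in §§2–3, Theorem C in §4 and Theorem D in §5. The proof of Theorem E, in §6, is independent of the other sections.

**Remark 0.3.** (i) Maps into a single orbit must be excluded from Theorem B, because for them the hypothesis is empty.

(ii) We do not prove analogues of Theorems C and D for strata of quadratic differentials.

## §1. Review of the dynamics on strata

Fix a closed oriented surface $S$ and a finite nonempty subset $\Sigma$, modelling the zeros and marked points, which are unlabelled. Let $\mathcal T$ be the space of marked translation surfaces of the type of $\mathcal H$. The mapping class group $\Gamma$ of $(S,\Sigma)$ acts properly discontinuously on $\mathcal T$ and commutes with $G$. Write $\pi:\mathcal T\to\mathcal H$ for the quotient map. The stabilizer of a point is its group of translation automorphisms. Objects attached to a second stratum carry a prime.

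Set $H=H^1(S,\Sigma;\mathbb R)$. The intersection pairing $\langle\ ,\ \rangle$ on $H$ has radical $H_0=\ker(H\to H^1(S;\mathbb R))$, on which $\Gamma$ acts through a finite group. The period map
$$\operatorname{per}=(a,b):\mathcal T\to H\times H,\qquad a=[\operatorname{Re}\omega],\quad b=[\operatorname{Im}\omega],$$
is a local homeomorphism, equivariant for $\Gamma$ and $G$. We often use *unique lifting*: two continuous maps from a connected space to $\mathcal T$ which have the same periods and agree at one point are equal.

For a real vector space $V$, let $\mathbb L(V)$ be the manifold of its $2$-dimensional subspaces, which we call *lines*. The span of independent vectors $v,w$ is written $v\vee w$. A family of lines is *concurrent* if its members share a nonzero vector.

For $x\in\mathcal T$ set $L(x)=a(x)\vee b(x)$. The area of $x$ is $\langle a(x),b(x)\rangle>0$, so $H=L(x)\oplus L(x)^\perp$. We call $x$ *periodic* if $g_tx\in\Gamma x$ for some $t>0$.

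**Theorem 1.1.** *Let $\mathcal M\subset\mathcal H$ be an orbit closure.*

(i) *There are a subspace $V\subset H$ and a connected component $N$ of $\operatorname{per}^{-1}(V\times V)$ such that $\pi(N)=\mathcal M$ and the distinct $\Gamma$-translates of $N$ form a locally finite family.*

(ii) *Every closed $G$-invariant subset of $\mathcal H$ is a finite union of orbit closures.*

(iii) *Periodic points are dense in $N$.*

*Proof.* For (i) and (ii), see [Eskin-Mirzakhani-Mohammadi], §2. For this formulation of (i), see [Smillie-Smillie-Weiss-Ygouf], §2.2, and [Smillie-Ygouf]. For (iii), see [Wright], §4. ∎

We keep the notation $V,N$, and write $\Gamma_N$ for the stabilizer of $N$. By (i), the surjection $N/\Gamma_N\to\mathcal M$ is proper.

**Proposition 1.2.** *Let $y\in\mathcal T$ and $\psi\in\Gamma$ satisfy $\psi y\in Gy$. Then $\psi$ preserves $L(y)$ and $L(y)^\perp$, and one of the following holds.*

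(i) *All eigenvalues of $\psi$ on $H$ are roots of unity.*

(ii) *$L(y)$ has a basis of eigenvectors $e_-,e_+$ with eigenvalues $\mu,\mu^{-1}$, where $|\mu|<1$. Every eigenvalue on $L(y)^\perp$ has modulus strictly between $|\mu|$ and $|\mu|^{-1}$.*

*Proof.* The class $\psi$ contains an affine automorphism. If its derivative is not hyperbolic, then a power of it is trivial or a multitwist ([Veech2]), which gives (i). Otherwise (ii) holds in absolute cohomology by [McMullen], Theorem 5.3, and the eigenvalues on $H_0$ are roots of unity. ∎

In case (ii) we call $\psi$ *hyperbolic*.

**Theorem 1.3.** (i) *For each $\rho>0$ there is a compact set $K_\rho\subset\mathcal H_1$ with the following property. If $x\in\mathcal H_1$ has no horizontal saddle connection shorter than $\rho$, then $u_sx\in K_\rho$ for an unbounded set of $s>0$.*

(ii) *Let $\mathcal C$ be a component of a stratum without marked points. The Masur–Veech measure on $\mathcal C_1$ is finite, has full support, and is ergodic for $g_t$ and for $u_s$. All Lyapunov exponents of the flat bundle $H^1(S;\mathbb R)$ over $g_t$ are nonzero.*

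*Proof.* For (i), see [Minsky-Weiss], §6. For (ii), see [Masur], [Veech1] and [Forni]. Ergodicity of $u_s$ follows from that of $g_t$ by Moore's theorem. ∎

In particular, such a component $\mathcal C$ is an orbit closure, with $V=H$.

**Lemma 1.4.** *For a path $c$ in $\mathcal T$, the following are equivalent: $\pi\circ c$ lies in one orbit; $L\circ c$ is constant; $c$ lies in one orbit.*

*Proof.* Under the first condition $L\circ c$ takes countably many values, so it is constant. Under the second, $\operatorname{per}c(s)=g(s)\operatorname{per}c(0)$ for a path $g(s)$ in $G$, and $c(s)=g(s)c(0)$ by unique lifting. The third condition clearly implies the first. ∎

**Lemma 1.5.** *Let $N_0\subset N$ be nonempty, open, and invariant under $G$ and $\Gamma_N$. For every connected open set $B\subset N$, the set $B\cap N_0$ is connected and dense in $B$.*

*Proof.* Put $Z=N\setminus N_0$. By local finiteness, $\pi(Z)$ is closed. The translates of $N$ other than $N$ meet $N$ in nowhere dense sets, so $\pi(Z)\ne\mathcal M$.

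By Theorem 1.1, $Z$ lies in a locally finite union of components $N_i$ of sets $\operatorname{per}^{-1}(V_i\times V_i)$, with $\pi(N_i)\subsetneq\mathcal M$. If $N_i$ meets $N$, then $V\not\subset V_i$, since otherwise $N\subset N_i$. So each $N\cap N_i$ is a closed submanifold of $N$ of codimension at least $2$. ∎

**Lemma 1.6.** *Let $x\in\mathcal H$ and $y\in\overline{\mathcal H'}$. Let $w:G\to\overline{\mathrm{GL}_2(\mathbb R)}$ be continuous, with $w(g)gy=gw(1)y$ for all $g$. Suppose that $w$ is bounded on $\{g: gx\in K\}$ for every compact $K\subset\mathcal H$. Then $w(1)$ is scalar.*

*Proof.* The continuous map $g\mapsto w(1)^{-1}g^{-1}w(g)g$ takes values in the countable stabilizer of $y$, so it is trivial. Thus $w(g)=gw(1)g^{-1}$.

Represent $w(1)$ by a matrix $M$, and let $r$ be a rotation. By Theorem 1.3(i), the polynomial $s\mapsto u_srMr^{-1}u_{-s}$ is bounded on an unbounded set, so it is constant. Hence $M$ commutes with every $r^{-1}Ur$, and is scalar. ∎

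**Definition 1.7.** A continuous map $\Phi:\mathcal M\to\overline{\mathcal H'}$ is *linear* if, near each point of $N$, the map $\Phi\circ\pi$ has a continuous lift $\tilde\Phi$ to $\mathcal T'$ with
$$\operatorname{per}\tilde\Phi(x)=A\operatorname{per}(x):=(Aa(x),Ab(x)),$$
where $A:V\to H'$ is linear and preserves the pairing.

By unique lifting, $g\mapsto g^{-1}\Phi(gx)$ is locally constant. So a linear map is $G$-equivariant, and in particular it factors through $\overline{\mathcal M}$. It also preserves area.

## §2. The local theory at closed geodesics

Let $f:\mathcal M\to\mathcal H'$ be continuous, and let $D\subset G$ be the group of positive diagonal matrices. Throughout this section, $N_0\subset N$ is a nonempty open set, invariant under $G$ and $\Gamma_N$, such that:

(a) the order of the automorphism group of $f(\pi x)$ is constant for $x\in N_0$;

(b) $f\circ\pi$ maps each $D$-orbit in $N_0$ into a $G$-orbit.

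We write (b′) for the stronger condition in which $D$ is replaced by $G$.

The map $\pi'$ is a covering over each locus where the automorphism group has a given order. So, by (a),
$$\hat N=\{(x,y)\in N_0\times\mathcal T' : \pi'y=f(\pi x)\}$$
is a covering space of $N_0$. It carries commuting actions of $\Gamma_N\times\Gamma'$ and of the universal covering group of $G$. The notions $\operatorname{per}$, $L$ and "periodic" on $\hat N$ refer to the first coordinate. Define
$$F:\hat N\to\mathbb L(H'),\qquad F(x,y)=L(y).$$
By Lemma 1.4, $F$ is invariant under $D$. Under (b′), it is invariant under the whole covering group.

**Definition 2.1.** A *box* is an open subset of $\hat N$ which $\operatorname{per}$ maps homeomorphically onto a product $B_1\times B_2$ of nonempty convex open subsets of $V$. On a box we write $F(a,b)$.

**Proposition 2.2.** *Let $\hat x=(x,y)$ be a periodic point of a box, with coordinates $(a_0,b_0)$.*

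(i) *There are $t>0$, $\phi\in\Gamma_N$ and $\psi\in\Gamma'$ such that $R=(\phi,\psi)\circ g_t$ fixes $\hat x$. Moreover, $\psi y\in Gy$ and $F\circ R=\psi\circ F$.*

(ii) *If $b\in B_2$ and $F(a_0,b)\neq L(y)$, then $\psi$ is hyperbolic and $e_-\in F(a_0,b)$. If $a\in B_1$ and $F(a,b_0)\ne L(y)$, then $\psi$ is hyperbolic and $e_+\in F(a,b_0)$.*

*Proof.* (i) Choose $t>0$ and $\phi\in\Gamma$ with $\phi g_tx=x$. Then $\phi$ permutes the finitely many translates of $N$ through $x$. After passing to a power, we may assume $\phi\in\Gamma_N$.

Write $g_t\hat x=(g_tx,y_1)$. By Lemma 1.4, $y_1\in Gy$. Also $\pi'y_1=\pi'y$, so $\psi y_1=y$ for some $\psi\in\Gamma'$. The assertions follow.

(ii) *Step 1.* Claim: $\psi^nF(a_0,b)\to L(y)$ as $n\to+\infty$.

We have $\phi a_0=e^{-t}a_0$ and $\phi b_0=e^tb_0$. For $\beta\in B_2$ put
$$c(\beta)=\frac{\langle a_0,\beta\rangle}{\langle a_0,b_0\rangle}>0,\qquad z(\beta)=\operatorname{diag}(1,c(\beta)^{-1})\cdot(a_0,\beta)\in\hat N.$$
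The vector $\delta(\beta)=\beta/c(\beta)-b_0$ lies in $\mathbb Ra_0\oplus L(x)^\perp$. On this subspace $e^{-t}\phi$ has spectral radius less than $1$, by Proposition 1.2. Hence
$$\operatorname{per}R^nz(\beta)=\bigl(a_0,\ b_0+(e^{-t}\phi)^n\delta(\beta)\bigr)\longrightarrow(a_0,b_0),$$
uniformly for $\beta$ in the segment from $b_0$ to $b$.

The path $\beta\mapsto R^nz(\beta)$ starts at $\hat x$. By unique lifting it lies in the box for large $n$, so $R^nz(b)\to\hat x$. Since $F(R^nz(b))=\psi^nF(a_0,b)$, the claim follows.

*Step 2.* For large $n$, the line $\psi^nF(a_0,b)$ is complementary to $L(y)^\perp$. So $F(a_0,b)$ is itself the graph of a nonzero linear map $\sigma:L(y)\to L(y)^\perp$, and $\psi^n\sigma\psi^{-n}\to0$.

The powers of a linear operator whose eigenvalues all have modulus at least $1$ do not contract any nonzero vector to $0$. This excludes case (i) of Proposition 1.2. In case (ii), evaluation at $e_-$ gives $(\mu^{-1}\psi)^n\sigma(e_-)\to0$, and the same remark gives $\sigma(e_-)=0$. Thus $e_-\in F(a_0,b)$.

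The second assertion follows in the same way, using $R^{-1}$ and exchanging the two coordinates. ∎

**Corollary 2.3.** *In any box the following hold.*

(i) *For each $a\in B_1$, the lines $F(a,b)$, $b\in B_2$, are concurrent.*

(ii) *Assume* (b′). *If all the lines $F(a,b)$ are concurrent, then $F$ is constant on the box.*

*Proof.* (i) By Proposition 2.2 this holds when $a$ is the first coordinate of a periodic point. Such $a$ are dense in $B_1$. The general case follows from the continuity of $F$ and the compactness of $\mathbb P(H')$.

(ii) Let $v$ be a common nonzero vector, and let $(a_0,b_0)$ be periodic. If $F(a_0,\cdot)$ is not constant, then $v\in\mathbb Re_-$. If $F(\cdot,b_0)$ is not constant, then $v\in\mathbb Re_+$. These cannot both happen. Therefore the open set
$$\{a:F(a,\cdot)\text{ is not constant}\}\times\{b:F(\cdot,b)\text{ is not constant}\}$$
contains no periodic point, and is empty.

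Suppose, say, that $F(a,b)=F(a)$ depends only on $a$. By $U$-invariance, $F(a+sb)=F(a)$ whenever $a,a+sb\in B_1$ and $b\in B_2$. Since $B_2$ contains a basis of $V$, the map $F$ is constant. The other case uses the transpose of $U$. ∎

**Proposition 2.4.** *Assume* (b′) *and $\dim V\ge3$. On some nonempty open subset of $\hat N$, either $F$ is constant, or $F=A\circ L$ for a linear map $A:V\to H'$ of rank at least $3$.*

*Proof.* Fix $\hat x\in\hat N$ with periods $(a_0,b_0)$. Put $L_0=a_0\vee b_0$ and choose a projection $\operatorname{pr}:V\to L_0$. For $\ell$ in a small neighbourhood $\Omega\subset\mathbb L(V)$ of $L_0$, let $j(\ell)$ be the point near $\hat x$ whose periods lie in $\ell$ and project to $(a_0,b_0)$.

Let $r_\theta$ denote the lifted rotation flow. By compactness, we may shrink $\Omega$ so that, for each $\theta\in[0,\pi]$, the set $r_\theta j(\Omega)$ lies in a box.

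Let $p\ne0$ lie on some member of $\Omega$. After rescaling $p$, we have $\operatorname{pr}(p)=a(r_\theta\hat x)$ for some $\theta\in[0,\pi]$. Then $a(r_\theta j(\ell))=p$ for every $\ell\in\Omega$ containing $p$. By Corollary 2.3(i), the corresponding lines $F(j(\ell))=F(r_\theta j(\ell))$ are concurrent.

So Theorem 6.1 applies to $F\circ j$. Let $\Omega'$ be the open set that it provides. The translates of $j(\Omega')$ by elements of $G$ near $1$ fill an open set, on which $F=F\circ j\circ L$. In the concurrent alternative, Corollary 2.3(ii) shows that $F$ is constant on a box. ∎

## §3. Orbit-preserving maps on orbit closures

We prove Theorem B under a slightly weaker hypothesis, which is needed in §5.

**Theorem 3.1.** *Let $f:\mathcal M\to\mathcal H'$ be continuous, with image not contained in one orbit. Suppose that there is a nonempty open $G$-invariant set $\mathcal U\subset\mathcal M$ such that $f$ sends each orbit in $\mathcal U$ into an orbit. Then $f=h\Phi$ in $\overline{\mathcal H'}$ for a unique pair $(h,\Phi)$, with $\Phi$ linear and $h:\mathcal M\to\overline{\mathrm{GL}_2(\mathbb R)}$ continuous.*

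*Proof. Step 0.* Uniqueness.

Let $\Phi_1,\Phi_2$ be equivariant maps that preserve area, and suppose that $\Phi_1=w\Phi_2$ with $w:\mathcal M\to\overline{\mathrm{GL}_2(\mathbb R)}$ continuous. Apply Lemma 1.6 to $g\mapsto w(gx)$ and $y=\Phi_2(x)$. It shows that $w(x)$ is scalar, and comparison of areas gives $w=1$. This proves uniqueness.

*Step 1.* The generic locus.

If $\dim V=2$, then $\mathcal M=\mathcal U$ is one orbit, which the hypotheses exclude. So $\dim V\ge3$. Let $N_0$ be the subset of $N\cap\pi^{-1}\mathcal U$ on which the automorphism group of $f(\pi x)$ has least order. It is open and invariant, and satisfies (a) and (b′).

We shall use the following remark:

(∗) Suppose that $A$ has rank at least $3$, and that $A\ell=A'\ell$ is a line for all $\ell$ in a nonempty open subset of $\mathbb L(V)$. Then $A'$ is a scalar multiple of $A$.

Indeed, each nonzero $v\in\ell$ lies on a nearby line $\ell_1$ with $A\ell_1\ne A\ell$, so $A'v\in A\ell\cap A\ell_1=\mathbb RAv$. Hence $A'=c_\ell A$ on $\ell$. The scalar is the same for lines that meet, and the lines near $\ell$ through a fixed vector span $V$.

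Consider the set of $x\in N_0$ above which $F$ is locally constant, and the set above which $F$ is locally of the form $A\circ L$ with $\operatorname{rank}A\ge3$. Both are open and invariant under $G$ and $\Gamma_N$. By Proposition 2.4, one of them is nonempty. Call it $N_1$.

Now let $x_0$ be any point of $N$, and let $y_0$ lie above $f(\pi x_0)$. Choose an open neighbourhood $B'$ of $y_0$ that is invariant under the stabilizer of $y_0$ and disjoint from its other $\Gamma'$-translates. Choose a connected open neighbourhood $B\subset N$ of $x_0$ with $f(\pi B)\subset\pi'B'$. Let $\hat B$ be a connected component of
$$\hat N\cap\bigl((B\cap N_1)\times B'\bigr).$$
By Lemma 1.5, $\hat B$ covers all of $B\cap N_1$, which is dense in $B$. If $(x,y)\in\hat B$ and $x\to x_0$, then $y\to y_0$.

*Step 2.* Claim: $N_1$ is not the locus where $F$ is locally constant.

Otherwise $F$ is constant on $\hat B$, with value $L(y_0)$ by continuity. Fix a compact neighbourhood $K$ of $1$ in $G$. For $(x,y)\in\hat B$ with $x$ close to $x_0$, we get $y\in Ky_0$. By density, $f\circ\pi$ maps a whole neighbourhood of $x_0$ into $\pi'(Ky_0)$.

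The orbit containing $f(\pi x)$ is thus locally constant on the connected space $N$. This contradicts the hypothesis.

By (∗), we therefore have $F=A\circ L$ on $\hat B$ for a single $A$ of rank at least $3$.

*Step 3.* Claim: $A$ multiplies the pairing by a nonzero constant.

Set $\kappa(a\vee b)=\langle Aa,Ab\rangle/\langle a,b\rangle$. This function is smooth and nowhere zero on $L(B\cap N_1)$.

Let $(x,y)\in\hat B$ be periodic, and take $\phi,\psi$ as in Proposition 2.2. The identity $F\circ R=\psi\circ F$ and (∗) give $A\phi=c\,\psi A$ for a scalar $c$. So $\kappa\circ\phi=c^2\kappa$. Evaluating at $L(x)$, we find $c^2=1$.

By Proposition 1.2, $\phi$ has no eigenvalue $1$ on the tangent space $\operatorname{Hom}(L(x),V/L(x))$. Hence $d\kappa$ vanishes at $L(x)$. Periodic points are dense, so $\kappa$ is constant. This proves the claim.

The sign of $\kappa$ does not depend on the choices, and is locally constant on the connected set $N_1$. Replacing $f$ by $\iota\circ f$ composes $A$ with the action of an orientation-reversing homeomorphism, and so changes this sign. We may therefore assume that it is positive. We rescale $A$ so that it preserves the pairing. It is then unique up to sign.

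*Step 4.* Construction of $h$ and $\Phi$ on $N$.

For $(x,y)\in\hat B$, define $h(x,y)\in G$ by
$$\operatorname{per}(y)=h(x,y)\cdot A\operatorname{per}(x).$$
Modulo $\pm1$ this depends only on $x$. It gives a continuous $\Gamma_N$-invariant function $h$ on $N_1$.

Since $A$ preserves the pairing, it is injective on $L(x_0)$. So $h(x,y)$ tends to some $h_0\in G$ as $x\to x_0$. As $x_0$ was arbitrary, $h$ extends continuously to $N$. Put $\Phi(x)=h(x)^{-1}f(\pi x)\in\overline{\mathcal H'}$.

For $(x,y)\in\hat B$ with $x$ near $x_0$, the point $h(x,y)^{-1}y$ is near $h_0^{-1}y_0$ and has periods $A\operatorname{per}(x)$. Let $\varsigma$ be the local inverse of $\operatorname{per}$ at $h_0^{-1}y_0$. Then $\varsigma\circ A\circ\operatorname{per}$ lifts $\Phi$ near $x_0$, first on $N_1$ and then everywhere by continuity. In particular, $\Phi$ is $G$-equivariant on $N$.

*Step 5.* Descent to $\mathcal M$.

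Let $x,x'\in N$ have the same image in $\mathcal M$, and put $w(g)=h(gx')^{-1}h(gx)$. Then
$$w(g)\,g\,\Phi(x)=g\,\Phi(x')=g\,w(1)\,\Phi(x).$$
Since $N/\Gamma_N\to\mathcal M$ is proper, Lemma 1.6 applies. So $w(1)$ is scalar, and it is trivial by comparison of areas. Thus $h$ and $\Phi$ descend to $\mathcal M$. They are continuous there, again by properness. ∎

**Corollary 3.2.** *Let $f:\mathcal M\to\mathcal M'$ be a homeomorphism of orbit closures carrying orbits onto orbits, where $\mathcal M$ is not a single orbit. Then $\Phi$ is a homeomorphism from $\overline{\mathcal M}$ onto $\overline{\mathcal M'}$ or onto $\overline{\iota\mathcal M'}$, and its inverse is linear.*

*Proof.* Replacing $f$ by $\iota\circ f$ if necessary, assume $\det h>0$. Write $f^{-1}=h'\Psi$. Then
$$x=h'(f(x))\,h(x)\,\Psi\Phi(x).$$
By Step 0, $\Psi\Phi=\mathrm{id}$ and $\det h'>0$. By symmetry, $\Phi\Psi=\mathrm{id}$. ∎

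## §4. Linear isomorphisms between strata

In this section and the next, $\mathcal C$ and $\mathcal C'$ are components of strata of genus at least two without marked points, and $N$ is a component of $\pi^{-1}\mathcal C$.

**Theorem 4.1.** *Let $f:\mathcal C\to\mathcal C'$ be a homeomorphism carrying orbits onto orbits. Then $\mathcal C=\mathcal C'$, and $f(x)=h(x)x$ in $\overline{\mathcal C}$ for a continuous map $h:\mathcal C\to\overline{\mathrm{GL}_2(\mathbb R)}$.*

Components of a stratum are distinguished by hyperellipticity and spin parity ([Kontsevich-Zorich]), so $\iota\mathcal C'=\mathcal C'$. By Corollary 3.2, it is enough to prove the next proposition. It is close to the classification of quasidiagonals in [Zhang]. We give a direct proof, which does not require the graph of $\Phi$ to be algebraic.

**Proposition 4.2.** *Let $\Phi:\overline{\mathcal C}\to\overline{\mathcal C'}$ be a linear homeomorphism with linear inverse. Then $\mathcal C=\mathcal C'$ and $\Phi=\mathrm{id}$.*

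Call a class in $H_1(S,\Sigma;\mathbb Z)$ *straight* on $x\in\mathcal T$ if it is represented by a nonempty concatenation of saddle connections with the same oriented direction.

**Lemma 4.3.** *The class of a saddle connection is primitive, and it is represented by a saddle connection on all nearby surfaces. If $x_n\to x$ and a class is straight on every $x_n$, then it is straight on $x$.*

*Proof.* A saddle connection either has distinct endpoints or is a simple closed curve with nonzero holonomy. In both cases its class is primitive. It persists because it is an edge of a triangulation.

For the last assertion, the Arzelà–Ascoli theorem gives a limit path on $x$ in the given class, whose length equals the modulus of its holonomy. Such a path has constant direction. ∎

**Lemma 4.4.** *Let $<_1,<_2$ be total orders on a finite set. Let $\Xi$ be the set of functions $\xi=1_I+1_J$, where $I$ and $J$ run over the initial segments of $<_1$ and $<_2$, including the empty and full ones. Then $\Xi$ determines the two orders up to interchange.*

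*Proof.* For $i\neq j$, the inequality $\xi_i\ge\xi_j$ holds throughout $\Xi$ exactly when $i$ precedes $j$ in both orders. Call $\{i,j\}$ an *edge* if the orders disagree on it. Thus $\Xi$ determines the edges, and the common order on all other pairs. We must show that the orientation of one edge by $<_1$ determines that of every edge.

First take edges $\{i,j\}$ and $\{i,k\}$. It is enough to know whether $i$ lies between $j$ and $k$ for $<_1$. If it does, it also does for $<_2$, and no $\xi$ has $(\xi_i,\xi_j,\xi_k)=(1,0,0)$. If it does not, then $i$ precedes both in one of the orders, and such a $\xi$ exists. This settles edges in the same connected component of the graph.

Next take edges $\{i,j\}$ and $\{k,l\}$ in different components, with $i<_1j$. If $k$ lay between $i$ and $j$ in one order, then the orders would agree on $\{i,j\}$. The same applies to the other three elements. So one pair precedes the other in both orders, and no initial segment separates both pairs.

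The equality $\xi_i-\xi_j=1$ requires $I$ to separate $i$ from $j$. Therefore some $\xi$ satisfies $\xi_i-\xi_j=\xi_k-\xi_l=1$ if and only if $k<_2l$. This determines the orientation of $\{k,l\}$. ∎

*Proof of Proposition 4.2. Step 0.* Two lattices.

By Baire's theorem, two local lifts of $\Phi$ as in Definition 1.7, defined on the same open set, differ on a smaller open set by an element of $\pm\Gamma'$. So their linear parts differ by that element. Applying this to $\Phi^{-1}\Phi$ and $\Phi\Phi^{-1}$, we see that the linear parts $A$ are invertible. Moreover, the lattice
$$\Lambda'=A^{t}H_1(S',\Sigma';\mathbb Z)\subset H_1(S,\Sigma;\mathbb R)$$
does not depend on the lift or on the point of $N$. In particular, it is $\Gamma_N$-invariant. Put $\Lambda=H_1(S,\Sigma;\mathbb Z)$.

Choose $x\in N$ consisting of a single horizontal cylinder, of height $1$. Such surfaces exist in every component ([Zorich]). Fix a lift $\tilde\Phi$ near $x$, and put $y=\tilde\Phi(x)$. Identify the two real homology groups by $A^t$. Then corresponding surfaces have the same periods, regarded as linear forms on homology.

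The Dehn twist in any cylinder of $x$ lies in $\Gamma_N$, as one sees by shearing that cylinder. So it preserves $\Lambda'$. Symmetrically, the twists in cylinders of $y$ preserve $\Lambda$.

*Step 1.* Claim: if $\gamma$ is the class of a saddle connection of $x$, then a positive multiple of $\gamma$ is primitive in $\Lambda'$ and straight on $y$. The same holds with $x$ and $y$ exchanged.

By Theorem 1.3(i), a surface $z$ has a horizontal saddle connection if and only if every compact set is missed by $Ug_tz$ for some $t$. This condition is preserved by the equivariant homeomorphism $\Phi$. After rotating, we conclude that $z$ and $\Phi(z)$ have the same directions of saddle connections.

Choose $x_n\to x$ such that no two linearly independent elements of $\Lambda\cup\Lambda'$ have parallel holonomy on $x_n$. This excludes only countably many proper quadrics. For large $n$, the class $\gamma$ is a saddle connection of $x_n$, so $\tilde\Phi(x_n)$ has a saddle connection in the same direction. Its class is a positive multiple of $\gamma$. Being primitive in $\Lambda'$, this multiple does not depend on $n$. Now apply Lemma 4.3.

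*Step 2.* Claim: $y$ is a single horizontal cylinder of height $1$, with the same classes of horizontal saddle connections as $x$.

Let $\gamma_1,\dots,\gamma_m$ be the horizontal saddle connections of $x$, oriented to the right. Each occurs once on the top and once on the bottom of the cylinder, and $\zeta=\sum\gamma_i$ is the class of the core. A *crossing* is a saddle connection that traverses the cylinder once, upwards. The $\gamma_i$ and any crossing form a basis of $\Lambda$.

Write $b=b(x)$. By Step 1, the horizontal saddle connections of $y$ span the hyperplane $\ker b$. So $b(\Lambda')=\eta\mathbb Z$ for some $\eta>0$. Integration of $\operatorname{Im}\omega$ maps $y$ to $\mathbb R/\eta\mathbb Z$, so $y$ is a union of horizontal cylinders. The intersection numbers with their cores are independent linear forms that vanish on $\ker b$. Hence there is only one cylinder, and its height is $\eta$.

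Let $\gamma_1',\dots,\gamma'_m$ and $\zeta'$ be the corresponding classes for $y$. By Step 1, the bases $(\gamma_i)$ and $(\gamma'_i)$ of $\ker b$ span the same cone. After renumbering, $\gamma_i'$ is a positive multiple of $\gamma_i$.

For $a$ near $a(x)$, the two surfaces with periods $(a,b)$ have areas $a(\zeta)$ and $\eta\,a(\zeta')$. These are equal, so $\zeta=\eta\zeta'$, and hence $\gamma_i=\eta\gamma_i'$.

The twist in the cylinder of $x$ acts by $v\mapsto v+b(v)\zeta$ and preserves $\Lambda'$. So $\eta\zeta=\eta^2\zeta'\in\Lambda'$, that is, $\eta^2\in\mathbb Z$. The twist $v\mapsto v+\eta^{-1}b(v)\zeta'$ preserves $\Lambda$, so $\eta^{-2}\in\mathbb Z$. Thus $\eta=1$.

*Step 3.* Claim: $\Lambda=\Lambda'$, and $x$ and $y$ have the same classes of crossings.

A parallelogram joining the two copies of $\gamma_1$ closes up to a cylinder of $x$. Its core has the class $\sigma$ of a crossing and meets $\gamma_1$ once. The twist in this cylinder sends $\gamma_1$ to $\gamma_1\pm\sigma$. Hence $\sigma\in\Lambda'$, so $\Lambda\subset\Lambda'$. Equality follows by symmetry.

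By Step 1, the class of a crossing of $x$ is now straight on $y$. Its height is $1$, so it is the class of a crossing of $y$. The converse is symmetric.

*Step 4.* End of proof.

Order $\{1,\dots,m-1\}$ by $<_1$, reading to the right along the top of $x$ from $\gamma_m$, and by $<_2$, reading to the left along the bottom from $\gamma_m$. Let $\sigma_0$ be a crossing from the left end of the bottom copy of $\gamma_m$ to the right end of the top copy. The classes of crossings are exactly
$$\sigma_0+\sum_{i<m}\xi_i\gamma_i+n\zeta\qquad(\xi\in\Xi,\ n\in\mathbb Z),$$
with $\Xi$ as in Lemma 4.4. Modulo $\mathbb Z\zeta$, the class $\sigma_0$ is the least of these for the coordinatewise order.

By Step 3, we may therefore choose the same class $\sigma_0$ for $y$, and $y$ has the same set $\Xi$. So the orders of $x$ and $y$ agree up to interchange. Rotation through $\pi$ interchanges the two orders, and preserves the lengths of the $\gamma_i$ and the holonomy of the distinguished crossing.

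These data determine the surface. Hence $y$ is isomorphic to $\pm x$, by an isomorphism that matches the bases $(\gamma_1,\dots,\gamma_m,\sigma_0)$ up to the same sign. Thus $\mathcal C=\mathcal C'$, and after changing the lift we have $\tilde\Phi(x)=x$ and $A=1$. So $\Phi$ is the identity on a nonempty open set. It is equivariant and there is a dense orbit, so $\Phi=\mathrm{id}$. ∎

## §5. Orbit equivalences between horocycle flows

**Theorem 5.1.** *Let $f:\mathcal C_1\to\mathcal C_1'$ be a homeomorphism carrying horocycles onto horocycles. Then $\mathcal C=\mathcal C'$ and $f(x)=u_{\tau(x)}dx$, where $d$ is diagonal, $\det d=\pm1$, and $\tau$ is continuous.*

We show that $f$ preserves the orbits of $P=DU$, and then those of $G$. Extend $f$ to a homeomorphism $\mathcal C\to\mathcal C'$ commuting with positive scalars. Call a surface *regular* if it has no nontrivial translation automorphism. Let $N_0\subset N$ be the regular locus, and $N_0^1$ its part of area one.

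**Lemma 5.2.** *The set $N_0$ is open, dense and connected. The map $f$ carries the regular locus onto the regular locus.*

*Proof.* Let a surface of genus $q\geq 2$ have automorphism group $\Delta\ne1$, with quotient of genus $q_0$. Then $1\le q_0<q$, and $H^\Delta$ has codimension $k\ge2(q-q_0)\ge2$ in $H$. This gives the first assertion.

Suppose that a non-regular point has regular image. Then it has a neighbourhood in $\mathcal C$ that is a topological manifold. In this neighbourhood choose a non-regular point whose group $\Delta$ has least order. By minimality, $\Delta$ acts freely on the unit sphere $S^{2k-1}$ normal to its fixed locus. The local model is the product of a Euclidean space and the cone over $S^{2k-1}/\Delta$. By local homology, $S^{2k-1}/\Delta$ is a homology sphere.

So $\Delta$ is perfect. By Zassenhaus's theorem, a nontrivial finite perfect group acting linearly and freely on a sphere is $\mathrm{SL}_2(\mathbb F_5)$ ([Wolf], §6.2). Its third homology is nonzero, which forces $k=2$ and $q=q_0+1$. The Riemann–Hurwitz formula now reads
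$$2q_0=120(2q_0-2)+\varrho,$$
where the ramification term $\varrho$ is $0$ or at least $60$. This is impossible. The same argument applies to $f^{-1}$. ∎

The proof of the next lemma uses a simple form of the shearing of nearby horocycles that underlies [Ratner].

**Lemma 5.3.** *Let $v:N_0^1\to H$ be continuous, $\Gamma_N$-equivariant and $U$-invariant. Then $v=\mu b+w$ for constants $\mu\in\mathbb R$ and $w\in H_0$. The same holds for maps to $H/H_0$, with $w=0$.*

*Proof.* Let $x\in N^1_0$ be a rescaled square-tiled surface. Then $u_\tau x=\phi x$ for some $\tau>0$ and some multitwist $\phi\in\Gamma_N$. Since $(\phi-1)^2=0$ on $H$, we have $\phi^n+\phi^{-n}=2$.

For $g\in\mathrm{SL}_2(\mathbb R)$, the value $v(gx)$ is a continuous function $\chi(\xi,\eta)$ of the bottom row of $g$. Replacing $g$ by $gu_{\pm n\tau}$, we get
$$\chi(\xi,\eta+n\tau\xi)+\chi(\xi,\eta-n\tau\xi)=2\chi(\xi,\eta).$$
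Take $\xi=s/(n\tau)$ with $|s|<\eta$, and let $n\to\infty$. We find that $\chi(0,\eta)$ is an affine function of $\eta>0$. Such points $x$ are dense, so
$$v(g_tx)=v_0(x)+e^{-t}v_1(x)\qquad\text{for all }x\in N_0^1,\ t\in\mathbb R.$$
Here $v_0,v_1$ are continuous and equivariant, and satisfy $v_0\circ g_t=v_0$ and $v_1\circ g_t=e^{-t}v_1$.

If $\phi g_tx=x$ with $t>0$, then $\phi v_1(x)=e^tv_1(x)$. So $v_1(x)\in\mathbb Rb(x)$, by Proposition 1.2. By density, $v_1=\mu b$ for a continuous $g_t$-invariant function $\mu$. By ergodicity, $\mu$ is constant.

The image of $v_0$ in $H/H_0=H^1(S;\mathbb R)$ is parallel along geodesics. By recurrence, it has Lyapunov exponent $0$ almost everywhere that it is nonzero. So it vanishes, by Theorem 1.3(ii).

Thus $v_0$ takes values in $H_0$, where $\Gamma_N$ acts through a finite group. By ergodicity it takes finitely many values, and by connectedness it is constant. The proof for $H/H_0$ is the same. ∎

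**Lemma 5.4.** *On the regular loci, $f$ and $f^{-1}$ send $P$-orbits into $P$-orbits.*

*Proof.* By Lemma 5.2, the flow $f^{-1}g_tf$ lifts to a flow $k_t$ on $N_0^1$ that commutes with $\Gamma_N$. Fix $t$, and put $a^*=a\circ k_t$ and $b^*=b\circ k_t$. Along a horocycle, $b^*$ and $a^*\wedge b^*$ take only countably many values. So they are $U$-invariant.

*Step 1.* By Lemma 5.3, $b^*=\mu b+v$ with constants $\mu\in\mathbb R$ and $v\in H_0$. Since $\langle a^*,b^*\rangle=1$, we have $\mu\ne0$, and we can write uniquely
$$a^*=\mu^{-1}a+\nu\, b^*+w,\qquad \nu(x)\in\mathbb R,\quad w(x)\in L(x)^\perp.$$
The class of $a^*$ modulo $b^*$ is $U$-invariant, so
$$w(u_sx)=w(x)+\mu^{-2}s\,v.$$

The image of $w$ in $H/H_0$ is therefore $U$-invariant. By Lemma 5.3 it is a multiple of $b$. It is orthogonal to $a$, so it vanishes. Thus $w$ takes values in $H_0$.

A $\Gamma$-invariant norm of $w$ is a continuous function on the regular part of $\mathcal C_1$. Recurrence of almost every horocycle then forces $v=0$. By Lemma 5.3, $w$ is constant.

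Write $\mu_t,w_t$ for the constants obtained at time $t$. They are continuous in $t$ and $\mu_0=1$, so $\mu_t>0$.

*Step 2.* Claim: $w_t=0$.

Otherwise some $x\in N_0^1$ has an oriented saddle connection $\gamma$ with $w_t(\gamma)<0$. Acting by $\mathrm{SL}_2(\mathbb R)$, we may assume that $\gamma$ is horizontal, points to the right, and is so short that
$$a(k_tx)(\gamma)=\mu_t^{-1}a(x)(\gamma)+w_t(\gamma)<0.$$

Along the path $s\mapsto k_sx$, the class $b$ changes only by scalars. Consider the set of $s$ for which $\gamma$ is straight on $k_sx$ and points horizontally to the right. It is closed, by Lemma 4.3. It is open, because the constituent saddle connections persist and remain horizontal. It contains $0$, so it contains $t$. This contradicts the displayed inequality.

*Step 3.* We now have $\operatorname{per}(k_tx)=p_t\operatorname{per}(x)$ for a path $p_t$ in $P$, so $k_tx=p_tx$. Thus $f^{-1}$ sends geodesics into $P$-orbits. It also respects horocycles and scaling, so it sends $P$-orbits into $P$-orbits. The assertion for $f$ follows by symmetry. ∎

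**Lemma 5.5.** *On the regular locus, $f$ sends orbits into orbits.*

*Proof.* Conditions (a) and (b) of §2 hold, and $F$ is $P$-invariant. Since $f$ is a homeomorphism, $F$ is an open map. So its values on a box are never concurrent. Let $u_r^-$ be the transpose of $u_r$. By Lemma 1.4, it suffices to show that $F\circ u_r^-=F$.

Take any box. If $F(a,b)$ depended only on $a$, it would be constant, as in the proof of Corollary 2.3(ii). So, after shrinking $B_1$, we may assume that no map $F(a,\cdot)$ is constant. By Corollary 2.3(i), the lines $F(a,b)$, $b\in B_2$, then have a unique common point $\alpha(a)\in\mathbb P(H')$. It depends continuously on $a$.

The map $\alpha$ is not constant, and $B_2$ contains a basis of $V$. So there are a number $s$ and a nonempty open set of pairs $(a,b)$ in the box with
$$a+sb\in B_1,\qquad \alpha(a)\ne\alpha(a+sb).$$
For such a pair and small $r$, put $b_r=b+ra$. Since $a+sb=(1-sr)a+sb_r$, the $P$-invariance gives $F(a,b_r)=F(a+sb,b_r)$. This line passes through $\alpha(a)$ and $\alpha(a+sb)$, so it does not depend on $r$.

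Every box thus contains a periodic point $\hat x$ with $F(u^-_r\hat x)=F(\hat x)$ for small $r$. Take $R$ as in Proposition 2.2. For arbitrary $r$ and large $n$,
$$\psi^nF(u_r^-\hat x)=F(R^nu_r^-\hat x)=F(u^-_{re^{-2nt}}\hat x)=F(\hat x)=\psi^nF(\hat x).$$
So $F\circ u_r^-=F$ on a dense set, and hence everywhere. ∎

*Proof of Theorem 5.1.* By Lemma 5.5 and Theorem 3.1, $f$ sends every orbit into an orbit, and so does $f^{-1}$. By Theorem 4.1, $\mathcal C=\mathcal C'$ and $f(x)=h(x)x$ in $\overline{\mathcal C}$. Here $|\det h|=1$.

Since $f(u_sx)\in Uf(x)$, the bottom row of $h(u_sx)u_s$ takes countably many values up to sign. So it is constant. If $h(x)$ has bottom row $\pm(\xi,\eta)$, then $h(u_sx)$ therefore has bottom row $\pm(\xi,\eta-s\xi)$.

Theorem 1.3(i) gives $\xi=0$. Then $|\eta|$ is $U$-invariant, and is constant on $\mathcal C_1$ by ergodicity. Hence $f(x)=\pm u_{\tau(x)}dx$, with $d$ and $\tau$ as required.

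If $-1$ acts trivially on $\mathcal C$, we are done. Otherwise the locus where $x\neq-x$ is dense and connected, by Lemma 1.5. The sign is constant there, and can be absorbed into $d$. ∎

**Corollary 5.6.** *The homeomorphisms of $\mathcal C_1$ that commute with the horocycle flow are the maps $\pm u_s$.*

*Proof.* Write $d=\operatorname{diag}(d_1,d_2)$. Commutation gives $\tau(u_sx)=\tau(x)+(1-d_1/d_2)s$. By recurrence $d_1=d_2$, and by ergodicity $\tau$ is constant. ∎

## §6. On maps of lines that preserve concurrency

**Theorem 6.1.** *Let $V,V'$ be finite-dimensional real vector spaces with $\dim V\ge3$. Let $\Omega\subset\mathbb L(V)$ be nonempty and open, and let $F:\Omega\to\mathbb L(V')$ be continuous. Suppose that, for each nonzero $p\in V$, the lines $F(\ell)$ with $p\in\ell\in\Omega$ are concurrent. Then there is a nonempty open set $\Omega'\subset\Omega$ such that one of the following holds.*

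(i) *The family $F(\Omega')$ is concurrent.*

(ii) *There is a linear map $A:V\to V'$ of rank at least $3$ with $F(\ell)=A\ell$ for all $\ell\in\Omega'$.*

We begin with the planar case, which is classical for injective maps.

**Lemma 6.2.** *Let $O\subset\mathbb R^2$ be convex and open. Let $\theta:O\to\mathbb R^2$ be continuous and send each chord of $O$ into an affine line. If $\theta(O)$ is not contained in an affine line, then $\theta$ is the restriction of a projective transformation.*

*Proof. Step 1.* Claim: if $\theta$ maps a connected open set $O_1$ into an affine line $l$, then it is constant on $O_1$.

The set of $v$ with $\theta(v)\notin l$ is nonempty and open. A chord through such a $v$ is sent into an affine line other than $l$, so $\theta$ is constant on its intersection with $O_1$. Near any point of $O_1$, the chords through two suitable points $v$ form a coordinate grid. So $\theta$ is locally constant on $O_1$.

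*Step 2.* Claim: $\theta$ is injective.

Suppose that $\theta(x)=\theta(y)$ with $x\ne y$. Choose $z$ off the chord $xy$ with $\theta(z)\ne\theta(x)$, and let $l$ join $\theta(x)$ to $\theta(z)$. For $w$ in a short interval $I$ about $z$ on the chord $yz$, we have $\theta(w)\in l\setminus\{\theta(x)\}$. So the chord $xw$ is sent into $l$.

By Step 1 and continuity, $\theta$ is constant on the triangle with vertex $x$ and base $I$. This contradicts $\theta(z)\ne\theta(x)$.

*Step 3.* It follows that $\theta$ maps segments homeomorphically onto segments, and, by Step 1, nondegenerate triangles onto nondegenerate triangles. Take barycentric coordinates $(t_i)$ on a triangle in $O$, and $(t_i')$ on its image. Segments through the vertices are preserved, so
$$t_1'/t_2'=\chi_1(t_1/t_2),\qquad t_2'/t_3'=\chi_2(t_2/t_3),\qquad t_1'/t_3'=\chi_3(t_1/t_3),$$
where the $\chi_i$ are increasing homeomorphisms of $(0,\infty)$.

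Thus $\chi_3(rs)=\chi_1(r)\chi_2(s)$, and so $\chi_i(r)=c_ir^\kappa$ with one exponent $\kappa>0$. The points $(1:r:1+r)$ are collinear, so the functions $1$, $r^\kappa$ and $(1+r)^\kappa$ are linearly dependent. Letting $r\to0$ and $r\to\infty$, we get $(1+r)^\kappa=1+r^\kappa$. Hence $\kappa=1$.

So $\theta$ is projective on each triangle, and therefore on the connected set $O$. ∎

*Proof of Theorem 6.1.* Assume that (i) holds for no $\Omega'$. Shrink $\Omega$ so that it is convex in an affine chart $\operatorname{Hom}(L_0,E)$ of $\mathbb L(V)$, where $V=L_0\oplus E$, and so that $F(\Omega)$ lies in such a chart of $\mathbb L(V')$. Two distinct members of $\Omega$ meet exactly when their difference has rank one.

*Step 1.* Good subspaces.

For a $3$-dimensional subspace $W\subset V$, put $\Omega_W=\{\ell\in\Omega:\ell\subset W\}$. Call $W$ *good* if $\Omega_W$ is nonempty and $F(\Omega_W)$ is not concurrent.

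Let $W$ be good. The lines of $F(\Omega_W)$ meet pairwise and are not concurrent, so they lie in one $3$-dimensional subspace $W'$. The set $\Omega_W$ is convex and open in an affine part of the dual projective plane of $W$, and its image lies in an affine part of the dual plane of $W'$. Collinearity in a dual plane means concurrency.

By Lemma 6.2, there is a linear isomorphism $A_W:W\to W'$ with
$$F(\ell)=A_W\ell\qquad(\ell\in\Omega_W).$$
Goodness is witnessed by three lines, so it is an open condition on $W$. We also note:

(†) If $W$ is good and $0\neq q\in\ell\in\Omega_W$, then $A_Wq$ spans the intersection of all the lines $F(m)$ with $q\in m\in\Omega$.

Indeed, this intersection is nonzero by hypothesis, and the lines $m\in\Omega_W$ already cut it down to $\mathbb RA_Wq$.

*Step 2.* Claim: a good subspace exists.

The map $F$ is not constant, and the maps of rank one span $\operatorname{Hom}(L_0,E)$. So there are meeting lines $p_0\vee q_1$ and $p_0\vee q_2$ in $\Omega$ with different images. Choose convex open neighbourhoods $Y$ of $p_0$ and $Q$ of $q_1$ such that, for all $p\in Y$ and $q\in Q$, the lines $p\vee q$ and $p\vee q_2$ lie in $\Omega$ and have different images. For $p\in Y$, let $\alpha(p)\in\mathbb P(V')$ be the unique point common to the images of the lines of $\Omega$ through $p$.

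Suppose that no subspace is good. For $W=\operatorname{span}(p,q,q_2)$, the family $F(\Omega_W)$ then has a common point. This point equals $\alpha(p')$ for every $p'\in Y\cap W$. So $\alpha(p+sq)=\alpha(p)$ whenever $p+sq\in Y$.

As $Q$ contains a basis of $V$, the map $\alpha$ is constant. Then (i) holds for the open set of lines of $\Omega$ that meet $Y$, which is a contradiction.

*Step 3.* Gluing the maps $A_W$.

Let $W_0$ be good. Choose a basis $p,v_0,w_0$ of $W_0$ such that $p\vee v_0$, $p\vee w_0$ and $p\vee(v_0+w_0)$ lie in $\Omega$. For this, take $p\vee v_0\in\Omega_{W_0}$ and $w_0$ close to $v_0$.

If $W$ is good and contains a member of $\Omega$ through $p$, then (†) allows us to normalize $A_W$ so that $A_Wp=A_{W_0}p$. Whenever $p\vee v\in\Omega_W$ for some good $W$, put
$$\lambda(v)=A_Wv.$$
This does not depend on $W$. Indeed, by (†) two choices are proportional on $p\vee v$, and they agree at $p$.

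For $v$ near $v_0$ and $w$ near $w_0$, the span of $p,v,w$ is good. Therefore
$$\lambda(v+w)=\lambda(v)+\lambda(w),\qquad\lambda(sv)=s\lambda(v)\quad(s\neq0).$$
For small $z\in V$, it follows that
$$A(z):=\lambda(v_0+z)-\lambda(v_0)=\lambda(v_0+w_0+z)-\lambda(v_0+w_0)=\lambda(w_0+z)-\lambda(w_0).$$
Hence $A(z+z')=A(z)+A(z')$ for small $z,z'$, and $A$ extends to an additive map on $V$.

For $v$ in a neighbourhood $Y_0$ of $v_0$, homogeneity gives $A(sv)=s\lambda(v)$ for small real $s$. By additivity this holds for all real $s$. Since $Y_0$ contains a basis, $A$ is linear, and $A=\lambda$ on $Y_0$.

*Step 4.* End of proof.

The maps $A$ and $A_{W_0}$ agree on $Y_0\cap W_0$, hence on $W_0$. So $A$ has rank at least $3$, and is injective on the lines near $p\vee v_0$.

If $\ell\in\Omega$ meets $Y_0$, then (†) gives $Av\in F(\ell)$ for all $v\in\ell\cap Y_0$. So $A\ell\subset F(\ell)$. Equality holds for $\ell$ near $p\vee v_0$, which proves (ii). ∎
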